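\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,hmargin=0.95in,vmargin=1.1in]{geometry}
\usepackage{algorithm,algpseudocode}
\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title{Stochastic Scheduling on Identical Machines\\ Has No Constant Approximation under ETH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider non-preemptive scheduling of $n$ stochastic jobs on $m$ identical machines. The job sizes are independent random variables with known distributions, and a size is revealed only by running the job. The task is to find an adaptive policy of small expected total weighted completion time. It is a long-standing question whether a constant approximation ratio can be achieved for arbitrary distributions.

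We answer this question in the negative. Under the Exponential Time Hypothesis, no polynomial-time algorithm achieves a ratio of $(\log\log n)^c$, for some constant $c>0$. This holds for unit weights and for every fixed $m\ge4$. We also give an $O((\log n)^{1/m}(\log\log n)^m)$-approximation for arbitrary weights and every fixed $m\ge 2$. Both results treat scheduling as a ranking problem with one valuation per time scale. The algorithm builds on the residual updates scheme of Azar and Gamzu.
\end{abstract}

\section{Introduction}

A \emph{stochastic job} $j$ has a random size $X_j\ge0$. Its distribution is known in advance, but its value becomes known only when the job completes. A \emph{policy} decides, at every moment, which jobs to start on the free machines. It may use everything observed so far and may leave machines idle, but it cannot interrupt a job. A job of size zero completes at once, and the policy sees this before its next decision. A \emph{list policy} starts the jobs in a fixed order, each as soon as a machine is free. We assume that the sizes are independent and have finite, explicitly listed supports. An algorithm \emph{implements} a policy if it reads the instance and then makes the decisions online. Its running time is its total computation on the worst realization. All algorithms in this paper are deterministic.

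We study min-sum scheduling of stochastic jobs. An instance consists of $m$ identical machines and $n$ stochastic jobs with weights $w_j>0$. Let $S_j$ and $C_j=S_j+X_j$ be the start and completion times of job $j$. The cost of a policy is $\E[\sum_jw_jC_j]$, and approximation ratios are measured against the least cost $\opt$ of any policy. The classical guarantees~\cite{MSU99} grow with $\Delta=\max_j\mathrm{Var}[X_j]/\E[X_j]^2$, which can be arbitrarily large. Whether a constant ratio is possible for all distributions has remained open~\cite{IMP15,EFMM19,GMZ23}. For unit weights, even an optimal policy running in polynomial time had not been ruled out~\cite{MPUZ26}.

\subsection{Our results}

Our main result, Theorem~\ref{thm:hard}, excludes a constant ratio under the Exponential Time Hypothesis (ETH). For every fixed $m\ge4$, and even for unit weights, a ratio of $(\log\log n)^c$ requires time $n^{(\log n)^{1-o(1)}}$. To our knowledge, no hardness of approximation was known for this problem.

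We also show, in Theorem~\ref{thm:alg}, that the best ratio grows slowly. For every fixed $m\ge2$ and arbitrary weights, we obtain a ratio of $O((\log d)^{1/m}(\log\log d)^m)$ in polynomial time, where $d=\min\{n,7m(1+\Delta)\}$. For fixed $m$, the previous bounds were $O(\log^2n)$ for unit weights~\cite{IMP15} and $O(\sqrt{1+\Delta})$ for arbitrary weights~\cite{ASV26}. No list policy can match our guarantee.

The two results come from one observation. A job is held up for time $t$ once $m$ jobs of size greater than $t$ have been started ahead of it. Each time scale $t$ therefore acts as a valuation with a threshold, and each scale prefers its own order of the jobs. Azar and Gamzu~\cite{AG11} showed how one order can serve many valuations: divide every contribution by the residual of its valuation, and use the fact that these quotients have a logarithmic sum. Our algorithm applies their idea to the time scales, and reweights the scales according to the jobs that are still running.

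The hardness proof runs this correspondence backwards, and encodes a hard ranking problem in the time scales. The obstacle is that only $O(\log n)$ scales can matter at once, so one scale per constraint would encode an instance small enough for brute force. We use the reweighting to get past this. A running job selects a few scales, and a \emph{pair} of selected scales addresses one decision. In this way, about $\sqrt N$ scales encode $N$ decisions.

\subsection{Applications}

\noindent{\bf Batch computing.} Consider a few servers that run builds or queries without preemption. Logs supply a distribution for the duration of each task, and the objective is the average time until a user receives an answer. When tasks are usually short but occasionally very long, $\Delta$ is large and the classical guarantees say little. Our algorithm indicates what a scheduler should do in this regime. When a task fails to finish, it should postpone the tasks that might stall for a similarly long time.

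\subsection{Previous work on special cases}

On one machine, ordering by $w_j/\E[X_j]$ is optimal~\cite{Rot66}. On parallel machines, M\"ohring, Schulz and Uetz~\cite{MSU99} proved that this rule has ratio $O(1+\Delta)$, and von Aspern, Schulz and Vairo~\cite{ASV26} recently improved the bound to $O(\sqrt{1+\Delta})$. For unit weights, Im, Moseley and Pruhs~\cite{IMP15} gave a list policy of ratio $O(\log^2n+m\log n)$. Theirs is the closest earlier algorithm, and we follow them in accounting separately for volume and for long jobs. Eberle et al.~\cite{EFMM19} showed that index policies have no distribution-independent guarantee.

More is known for unit-weight Bernoulli jobs, which have one possible non-zero size each. Gupta, Moseley and Zhou~\cite{GMZ23} obtained a ratio of $\tilde O(\sqrt m)$; our decomposition of the cost by remaining weight follows their batched free times. Antoniadis et al.~\cite{AHSU25} gave a PTAS for a constant number of sizes, and Hwang~\cite{Hwa26} gave a QPTAS for arbitrary sizes. Moseley et al.~\cite{MPUZ26} proved that computing the optimal cost exactly is \#P-hard for two-point distributions. In their instances, an optimal policy is easy to find.

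\subsection{Other related work}

Residual updates have been extended to stochastic and scenario-based ranking~\cite{INZ16,NKN20}. Our reweighting of the scales is that of a Bayesian mixture, and the resulting telescoping product is familiar from prediction under logarithmic loss~\cite{CL06}. Our reduction starts from the PCP of Moshkovitz and Raz~\cite{MR10} and a covering gadget in the style of Lund and Yannakakis~\cite{LY94}. Reductions of size about $2^{\sqrt N}$ are an established route from ETH to quasi-polynomial lower bounds~\cite{AIM14}.

\section{A Residual Updates Scheme for Scheduling}\label{sec:alg}

This section presents the algorithm. We assume that $n>m\ge2$ and that $\E[X_j]>0$ for all $j$, as jobs of mean zero can be run first. A \emph{dyadic} number is an integer power of two. A job is \emph{$t$-long} if $X_j>t$, and we write $p_j(t)=\Pr[X_j>t]$.

\subsection{The algorithm}

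Let $K=2^\kappa$ be the least power of two that is at least $2\log_2d$. Set $\lambda=1+(m+1)\ln K$ and $\alpha=\lceil2^{m+2}\lambda K^{1/m}\rceil$. A \emph{level} is a dyadic number $r$ with $\min_jw_j/(2\alpha)<r\le w([n])/\alpha$. Level $r$ is \emph{active} while the unstarted jobs have weight at least $\alpha r$.

We first attach $K$ time scales to every level. For a dyadic $t$, sort the jobs with $\E[X_j]\le t$ by non-decreasing $\E[\min\{X_j,t\}]/w_j$. Let $G(t)$ be the shortest prefix on which $\sum_j\E[\min\{X_j,t\}]$ reaches $4mt$, or the whole list if there is none. Let $\tau_r$ be the least dyadic $t$ with $w([n]\setminus G(t))\le r$, and put
$$
G_r=G(\tau_r),\qquad \cT_r=\{2^i\tau_r:0\le i<K\}.
$$

Next, we define residuals. The \emph{$t$-order} sorts all jobs by non-decreasing $p_j(t)/w_j$. The \emph{residual} $R_t(j)$ is the total weight of $j$ and the jobs after it in the $t$-order. A small residual means that scale $t$ wants $j$ to be late. For a level $r$, a scale $t\in\cT_r$ and a set $A$ of jobs, let
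$$
\varphi_{r,t}(j)=\begin{cases}\min\{K,\,r/R_t(j)\}&R_t(j)\le K^mr,\\0&\text{otherwise,}\end{cases}
\qquad
Z_r(A)=\sum_{t\in\cT_r}\prod_{j\in A}\varphi_{r,t}(j).
$$
Thus $Z_r(\emptyset)=K$. The quotient $Z_r(A\cup\{j\})/Z_r(A)$ is an average of $\varphi_{r,t}(j)$ over the scales. It gives more influence to the scales at which the jobs of $A$ have small residuals. The algorithm evaluates these averages for subsets $A$ of the running jobs. Appendix~\ref{app:list} shows that some dependence on the observed history is necessary.

\begin{algorithm}
\caption{Residual Updates over Time Scales}
\begin{algorithmic}[1]
\Require $n$ weighted stochastic jobs and $m$ machines
\Ensure A schedule, constructed online
\While{some job is unstarted}
\State Wait until a machine is free, and let $B$ be the set of running jobs
\ForAll{active levels $r$ and unstarted jobs $j$}
\State $P_{rj}\leftarrow\mathbf 1[j\notin G_r]+\sum_{A\subseteq B:\,Z_r(A)>0}Z_r(A\cup\{j\})/Z_r(A)$
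\EndFor
\State Start an unstarted job $j$ that minimizes $\sum_{r\text{ active}}P_{rj}$
\EndWhile
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

The analysis has two parts. A deterministic argument restricts which sets of $m$ jobs can occupy all machines together. We then charge the delay caused by these sets to the optimal policy, one scale at a time.

\begin{theorem}\label{thm:alg}
For every fixed $m\ge2$, the algorithm runs in polynomial time and has cost $O((\log d)^{1/m}(\log\log d)^m)\cdot\opt$.
\end{theorem}
\begin{proof}
The numbers of levels and of candidate scales are polynomial in the input length, and $|B|\le m-1$. This gives the running time. We use the following notation.
\begin{itemize}
\item $T_r$ is the last time at which the algorithm starts a job while level $r$ is active.
\item $S_j^*$ and $C_j^*$ refer to an optimal policy, and $g(t)=\sum_jw_j(\Pr[S_j^*>t]+p_j(t))$. The function $g$ is non-increasing and has integral $\opt$, so $\sum_{t\text{ dyadic}}t\,g(t)\le2\opt$.
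\item $\nu_t(x)=\min\{1,\sum_{j:R_t(j)>x}p_j(t)\}$.
\item A set $e$ of $m$ jobs is \emph{$(r,t)$-admissible} if $e\subseteq G_r$, every $j\in e$ has $R_t(j)>r/K$, and $\prod_{j\in e}R_t(j)>r^m$.
\end{itemize}
Suppose that the jobs starting after time $x$ have weight $W>0$. The largest level $r\le W/\alpha$ satisfies $W<2\alpha r$ and $T_r>x$. Integrating over $x$ gives
\begin{equation}\label{eq:levels}
\sum_jw_jS_j\le2\alpha\sum_rr\,T_r .
\end{equation}

\begin{lemma}\label{lem:residual}
Every job started while $r$ is active lies in $G_r$. If $m$ jobs run together at a time before $T_r$, then they form an $(r,t)$-admissible set for every $t\in\cT_r$.
\end{lemma}
\begin{proof}
We begin with a form of the residual inequality of Azar and Gamzu~\cite{AG11}. The intervals $(R_t(j)-w_j,R_t(j)]$ are disjoint, and $\varphi_{r,t}(j)$ is a non-increasing function of $R_t(j)$. Hence
$$
\sum_jw_j\varphi_{r,t}(j)\le\int_0^{K^mr}\min\{K,r/x\}\,dx=\lambda r .
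$$
The same bound holds for every average over the scales. Since $B$ has at most $2^{m-1}$ subsets, $\sum_jw_jP_{rj}\le r+2^{m-1}\lambda r\le2^m\lambda r$. If the unstarted weight is $W$, then the active levels sum to at most $2W/\alpha$. By averaging, the selected job satisfies
$$
\sum_{r\text{ active}}P_{rj}\le2^{m+1}\lambda/\alpha\le K^{-1/m}/2 .
$$
In particular, it lies in $G_r$ for every active $r$. The term $A=\emptyset$ gives $\varphi_{r,t}(j)<K$, and therefore $R_t(j)>r/K$.

Now let $j_1,\dots,j_m$ run together before $T_r$, indexed in the order in which they were started, and let $A_i=\{j_1,\dots,j_i\}$. When $j_i$ was started, level $r$ was active and all of $A_{i-1}$ was running. Thus $Z_r(A_i)\le Z_r(A_{i-1})K^{-1/m}/2$; this also holds if $Z_r(A_{i-1})=0$. These inequalities telescope to
$$
\prod_{i=1}^m\varphi_{r,t}(j_i)\le Z_r(A_m)\le2^{-m}.
$$
If all the residuals are at most $K^mr$, then $\varphi_{r,t}(j_i)=r/R_t(j_i)$ for all $i$, and we are done. Otherwise, the product of the residuals exceeds $K^mr(r/K)^{m-1}>r^m$.
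\end{proof}

The next two lemmas are our lower bounds on $\opt$. The first accounts for volume, and the second for long jobs.

\begin{lemma}\label{lem:volume}
We have $\sum_rr\tau_r\le8\opt$. Moreover, every level $r$ satisfies
$$
\sum_{j\in G_r}\E[\min\{X_j,\tau_r\}]\le5m\tau_r\qquad\text{and}\qquad\sum_{j\in G_r}\E[X_j]\le d\tau_r .
$$
\end{lemma}
\begin{proof}
Every schedule has $\sum_{j:S_j\le t}\min\{X_j,t\}\le2mt$. Since $S_j^*$ is independent of $X_j$, we get $\sum_j\Pr[S_j^*\le t]\,\E[\min\{X_j,t\}]\le2mt$. A job with $\E[C_j^*]\le t/2$ has $\E[X_j]\le t$ and $\Pr[S_j^*\le t]\ge1/2$. The truncated means of these jobs thus sum to at most $4mt$, and the greedy prefix $G(t)$ has at least their weight. Let $W_t$ be the weight of the jobs with $\E[C_j^*]>t/2$. Then $r<W_t$ for every dyadic $t<\tau_r$, and so
$$
\sum_rr\tau_r=\sum_rr\sum_{t<\tau_r}t\le2\sum_tt\,W_t\le8\opt ,
$$
where $t$ ranges over dyadic numbers.

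The bound $5m\tau_r$ holds because each job adds at most $\tau_r$ to the prefix. The means in $G_r$ clearly sum to at most $n\tau_r$. Finally, let $y=(1+\Delta)\tau_r$. For $j\in G_r$ we have $\E[X_j^2]\le y\,\E[X_j]$. Since $\min\{x,y\}\ge x-x^2/(4y)$,
$$
(1+\Delta)\,\E[\min\{X_j,\tau_r\}]\ge\E[\min\{X_j,y\}]\ge\tfrac34\E[X_j].
$$
Hence the means also sum to at most $7m(1+\Delta)\tau_r$.
\end{proof}

\begin{lemma}\label{lem:long}
For every $t>0$, we have $\int_0^\infty\nu_t(x)^m\,dx\le(4m)^mg(t)$.
\end{lemma}

The proof of Lemma~\ref{lem:long} is an exchange argument, and is given in Appendix~\ref{app:long}.

\medskip\noindent{\bf The duration of a level.} Before time $T_r$, all machines are busy with jobs of $G_r$. The moments at which some running job has size at most $\tau_r$ have total length at most $\sum_{j\in G_r}\min\{X_j,\tau_r\}$. At any other moment, the least size in the running set $e$ lies in $(t,2t]$ for a dyadic $t\ge\tau_r$. All jobs of $e$ are then $t$-long, and they run together for at most $2t$ time.

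If $t\notin\cT_r$, then $t\ge d^2\tau_r$, and Markov's inequality gives $\sum_{j\in G_r}p_j(t)\le d\tau_r/t\le1$. These scales contribute at most $\sum_t2t(d\tau_r/t)^2\le4\tau_r$ in expectation. If $t\in\cT_r$, then $e$ is admissible by Lemma~\ref{lem:residual}. Admissibility does not depend on the realization, so
\begin{equation}\label{eq:T}
\E[T_r]\le(5m+4)\tau_r+\sum_{t\in\cT_r}2t\,\Phi(r,t),
\qquad\text{where}\quad
\Phi(r,t)=\sum_{e\ (r,t)\text{-admissible}}\ \prod_{j\in e}p_j(t).
\end{equation}

\noindent{\bf Summing over the levels.} Let $\{j_1,\dots,j_m\}$ be $(r,t)$-admissible, and let $i_a$ be the largest integer with $2^{i_a}r<R_t(j_a)$. Then $i_a\ge-\kappa$ for all $a$, and $\sum_ai_a>-m$. We may lower some of the $i_a$, keeping them at least $-\kappa$, until their sum is exactly $-m$. At most $(m\kappa)^{m-1}$ vectors $i$ arise in this way. Since $\sum_{j\in G_r}p_j(t)\le5m$ for $t\in\cT_r$,
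$$
\Phi(r,t)\le(5m)^m\sum_i\prod_{a=1}^m\nu_t(2^{i_a}r).
$$
Fix $i$ and write $x_a=2^{i_a}r$. The geometric mean of the $x_a$ is $r/2$, so the AM--GM inequality yields $r\prod_a\nu_t(x_a)\le\frac2m\sum_ax_a\nu_t(x_a)^m$. As $\nu_t$ is non-increasing, the sum of the right side over all dyadic $r$ is at most $4\int_0^\infty\nu_t(x)^mdx$. By Lemma~\ref{lem:long},
$$
\sum_{r:\,t\in\cT_r}r\,\Phi(r,t)\le4(20m^2)^m(m\kappa)^{m-1}g(t).
$$
Together with~\eqref{eq:T} and Lemma~\ref{lem:volume}, this gives $\sum_rr\,\E[T_r]=O(\kappa^{m-1})\cdot\opt$. The theorem follows from~\eqref{eq:levels}, because $\alpha=O(\kappa K^{1/m})$ and $\sum_jw_j\E[X_j]\le\opt$.
\end{proof}

\section{An Inapproximability Result}\label{sec:hard}

We now prove that no constant ratio is possible. By the sparsification lemma~\cite{IPZ01}, ETH implies that 3SAT formulas of size $s$ cannot be decided in time $2^{s^{1-\Omega(1)}}$. We reduce such a formula to a hitting set instance, then to a ranking game, and finally to a scheduling instance with $2^{s^{1/2+o(1)}}$ jobs. The notation of this section is independent of Section~\ref{sec:alg}, and hidden constants depend only on $m$.

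\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that the following holds for every fixed $m\ge4$ and $\eta\in(0,1)$. Unless ETH fails, no algorithm with running time $n^{O((\log n)^{1-\eta})}$ implements a $(\log\log n)^c$-approximate policy for all large instances with $n$ unit-weight jobs and $m$ machines. This remains true for instances of encoding length $n^{O(1)}$.
\end{theorem}
\begin{proof}
We start by describing the intermediate problems.

\medskip\noindent{\bf A ranking game.} There is a finite set of \emph{boxes}, each of weight $1/D$, so a set $P$ of boxes has weight $w(P)=|P|/D$. There are also $K$ \emph{valuations}. Valuation $t$ has a \emph{coefficient} $b_t>0$, and gives a \emph{mass} $a_j^t\ge0$ to each box $j$. The \emph{measure} of a set $e$ of boxes is
$$
M(e)=\sum_{t=1}^Kb_t\prod_{j\in e}a_j^t .
$$
In the \emph{$k$-mine game}, an unknown set $e$ of $k$ boxes holds mines. A \emph{strategy} opens the boxes one at a time, and each choice may depend on where mines have been found. Let $W(e)$ be the weight of the boxes that are still closed just after the last mine is found. The cost of the strategy is $\sum_{|e|=k}M(e)W(e)$. We denote the least cost in the $m$-mine game by $\val$.

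Let $U\ge2$ be an integer upper bound on $K$, on the total weight, on the total mass of each valuation, and on all $b_t$ and $1/b_t$. Set $\beta=(2U)^{m+4}$. We turn each box $j$ into a job of unit weight. For each $t\in[K]$, this job has size $s_t=b_t\beta^{mt}$ with probability $a_j^t\beta^{-t}$. With the remaining probability, its size is zero. The sizes $s_t$ increase with $t$, and the expected number of non-zero jobs is at most $2U/\beta\le1/2$. A realization is \emph{pure} if exactly $m$ jobs are non-zero and they all have the same size.

\begin{lemma}\label{lem:transfer}
Suppose that $D\ge\beta^{mK+1}$. For every policy, the pure realizations contribute at least $D\cdot\val/2$ to $\E[\sum_jS_j]$. Moreover, $\opt\le D(\val+2)$.
\end{lemma}
\begin{proof}
Given a policy, we define a strategy by simulation. We report that empty boxes complete at once and that mines never complete, and we open the boxes in the order in which they are started. If the policy starts no further job, or if the simulated history becomes impossible, we open the remaining boxes in any order.

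Consider the pure realization in which the jobs of $e$ have size $s_t$. Its probability is at least $\frac12\beta^{-mt}\prod_{j\in e}a_j^t$. Before time $s_t$, the actual run agrees with the simulation. The jobs started before $s_t$ thus form a prefix of the order of the strategy. This prefix cannot extend past the last mine, because all machines are busy from then on. Hence at least $D\,W(e)$ jobs start at time $s_t$ or later. Summing over $e$ and $t$ proves the first statement.

For the second statement, follow an optimal strategy at time zero, treating non-zero jobs as mines. Once $m$ mines are found, continue in any order without idling. If fewer than $m$ jobs are non-zero, no job waits. If the non-zero jobs form an $m$-set $e$, then $D\,W(e)$ jobs wait, each for time $\min_{j\in e}X_j$. If more jobs are non-zero, consider a machine that receives none of the $m-1$ largest. Its load bounds every start time, and is at most $\sum_{|e|=m}\min_{j\in e}X_j$. In this last case, every $e$ has a non-zero job outside it. That event is independent of the sizes in $e$, and has probability at most $2U/\beta$. As there are at most $DU$ jobs,
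$$
\E\Big[\sum_jS_j\Big]\le D\sum_{|e|=m}\E\Big[\min_{j\in e}X_j\Big]\Big(W(e)+\frac{2U^2}\beta\Big).
$$
Put $\tilde a_j^t=\beta^t\Pr[X_j\ge s_t]$, so that $\E[\min_{j\in e}X_j]\le\sum_tb_t\prod_{j\in e}\tilde a_j^t$. We have $\tilde a^t_j\ge a^t_j$ and $\sum_j(\tilde a_j^t-a_j^t)\le2U/\beta$. It follows that
$$
\sum_{|e|=m}\prod_{j\in e}\tilde a_j^t\le(2U)^m
\qquad\text{and}\qquad
\sum_{|e|=m}\Big(\prod_{j\in e}\tilde a_j^t-\prod_{j\in e}a_j^t\Big)\le\frac{(2U)^m}\beta .
$$
Therefore $\E[\sum_jS_j]\le D(\val+3U^4(2U)^m/\beta)\le D(\val+1)$. Finally, $\sum_j\E[X_j]\le U^3\beta^{mK}\le D$.
\end{proof}

\noindent{\bf A hitting set problem.} The following claim is a routine consequence of~\cite{MR10}. We derive it in Appendix~\ref{app:hitting}.

\begin{claim}\label{cl:hitting}
There is a constant $c>0$ with the following property. Let $\gamma=\lceil(\log s)^{2c}\rceil$. A 3SAT formula of size $s$ can be mapped in polynomial time to $h=s^{o(1)}$ disjoint classes of elements with non-negative prices, and a list $\cE$ of tuples, each having one element from every class. The classes and $\cE$ have size at most $N$, where $s\le N\le s^{1+o(1)}$, and each class has total price $1+\gamma$. For some $\delta=s^{-o(1)}$:
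\begin{itemize}
\item if the formula is satisfiable, then some set of elements of price $2$ meets all tuples;
\item otherwise, every set of price less than $\gamma$ misses at least a $\delta$ fraction of the tuples.
\end{itemize}
\end{claim}

Let $\rho$ be the least power of two such that $q=\rho^{2m+1}$ satisfies $q^4\ge N$. Set
$$
\Lambda=\rho^2q^{2m},\qquad\zeta=\rho\Lambda^m,\qquad\sigma=\zeta^6 .
$$
All three are constant powers of $\rho$, whereas $h$, $\gamma$ and $1/\delta$ are $\rho^{o(1)}$. We assume throughout that $s$ is large.

\medskip\noindent{\bf Two kinds of links.} A link is a group of valuations that asks for one set of boxes to be opened before another. Each of its valuations has a \emph{head} $J$, over which it spreads mass $1$ uniformly, and a disjoint \emph{tail} $L$, which carries the rest of its mass.
\begin{itemize}
\item A \emph{drop} from $J$ to $L$ requires $w(J)=\zeta\,w(L)$. It is a single valuation with coefficient $1/(\rho\,w(J))$ that spreads mass $\Lambda$ uniformly over $L$.
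\item A \emph{rung} from $P$ to $Q$ requires $w(Q)=\rho\,w(P)$. Each of $P$ and $Q$ is split into $q^2$ equal \emph{cells}, indexed by $\mathbb F_q^2$. There is one valuation for each $(y,z)\in\mathbb F_q^2$. Its head $J$ is the union of the cells $(x,yx+z)$ of $P$, over $x\in\mathbb F_q$. Its tail $L$ is the cell $(y,z)$ of $Q$, over which it spreads mass $\rho^2$ uniformly. Its coefficient is $1/(\rho q^2w(J))$. Note that $w(J)=\rho^{2m}w(L)$.
\end{itemize}
A drop leads from a heavy set to a light one, and a rung leads the other way. A \emph{ladder} is a sequence of disjoint sets, called its blocks, with a rung from each block to the next. Each block has a single partition into cells.

The next two claims show that violating a link is expensive, and that respecting links is cheap. They concern the $k$-mine game, for $k\in\{m-1,m\}$, played on any subset of the boxes. Boxes outside this subset count as open. The \emph{blank run} of a strategy is the order in which it opens the boxes while it finds no mine.

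\begin{claim}\label{cl:violate}
Consider a period of the blank run.
\begin{enumerate}
\item[(a)] Take a valuation with head $J$ and coefficient $b$. Suppose that at least an $f$ fraction of $J$ stays closed throughout the period, where $f|J|\ge m$, and that tail boxes of total mass $\mu$ are opened in it. Then the valuation contributes at least $b\mu(f/m)^mw(J)$ to the cost.
\item[(b)] Take a rung from $P$ to $Q$ whose cells have at least $4m$ boxes each. If at least half of $P$ stays closed and at least a quarter of $Q$ is opened in the period, then the rung contributes $\Omega(\rho)$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) Let $l$ be a tail box opened in the period, and let $J'$ be the closed part of $J$ at that moment. Consider the mine sets $\{l\}\cup e'$, where $e'\subseteq J'$ and $|e'|=k-1$. On each of them, the first mine found is $l$. Map $e'$ to the positions of its members in the order in which the strategy then opens $J'$. This is a bijection onto the $(k-1)$-subsets of $\{1,\dots,|J'|\}$. Hence the number of boxes of $J'$ left closed, summed over $e'$, is $\binom{|J'|}k\ge(f|J|/k)^k$. Each of these mine sets receives measure $b\,a_l|J|^{1-k}$ from the valuation, where $a_l$ is the mass of $l$. Together they contribute at least $b\,a_l(f/k)^kw(J)$. Now sum over $l$.

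(b) Choose $(y,z)$ uniformly at random. The values $yx+z$, for $x\in\mathbb F_q$, are uniform and pairwise independent. At the end of the period, the closed fraction of the corresponding head therefore has mean at least $1/2$ and variance at most $1/(4q)$. By Chebyshev's inequality, it is below $1/4$ with probability at most $4/q\le1/8$. Thus at least $|Q|/8$ of the boxes opened in the period lie in tails whose heads stay a quarter closed. Their masses sum to at least $\rho^2q^2/8$, and part (a) applies with $f=1/4$.
\end{proof}

A \emph{path} is a sequence $P_1,\dots,P_z$ of disjoint sets of closed boxes, with a link between every two consecutive sets. We put $P_i=\emptyset$ for $i>z$. The link between $P_i$ and $P_{i+1}$ is either a rung from $P_i$ to $P_{i+1}$, or a \emph{single link}. The latter is one valuation with coefficient $1/(\rho\,w(J))$ and tail mass at most $\Lambda$. The closed boxes of its head lie in $P_i$, those of its tail lie in $P_{i+1}$, and
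\begin{equation}\label{eq:path}
w(P_i)\le2w(J),\qquad w(P_{i+1})+w(P_{i+2})\le3w(J)/\Lambda^m .
\end{equation}
For a single link, we also require that $J=P_i$ if $P_i$ is a block of a ladder.

\begin{claim}\label{cl:respect}
For the valuations of a path of $z$ sets, there is a strategy of cost $O(z/\rho)$.
\end{claim}
\begin{proof}
Open the boxes outside the path, and then $P_1,P_2,\dots$, until a mine is found, say in $P_i$. Let $C$ be the cell of this mine, or $C=\emptyset$ if $P_i$ is not split into cells. Open everything outside $P_i\cup P_{i+1}$, in any order, and continue as follows.
\begin{itemize}
\item If no rung leaves $P_i$, open $P_i\setminus C$, then $C$, and then $P_{i+1}$.
\item If a rung leaves $P_i$, open $P_i\setminus C$, then $P_{i+1}$, and then $C$, with one exception. If the second mine is found outside $C$, then at most one valuation of the rung gives mass to both mines. In that case, first open everything outside its $J\cup L$, and finish with $J\setminus C$, $L$ and $C$, in this order.
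\end{itemize}

Fix a valuation of the link between $P_i$ and $P_{i+1}$, and a mine set $e\subseteq J\cup L$. Suppose first that the link is single. If $e\subseteq J$, then $W(e)\le w(P_i)+w(P_{i+1})=O(w(J))$. If $e$ meets $L$, then $W(e)\le w(P_{i+1})+w(P_{i+2})\le3w(J)/\Lambda^m$, wherever the first mine lies. The valuation therefore contributes $O(1+(1+\Lambda)^m/\Lambda^m)/\rho=O(1/\rho)$.

Suppose next that the link is a rung. There are three cases.
\begin{itemize}
\item If $e\subseteq L$, then $C=L$. At most $P_{i+2}$ is opened after $C$, and only if the next link is single. By~\eqref{eq:path}, $W(e)\le2w(L)$.
\item If the first mine is in $J$ and another mine shares its cell, then $W(e)\le w(C)\le w(L)$.
\item Otherwise, the second mine identifies the valuation. It is not the last mine, since $k\ge3$. Hence $W(e)\le w(J)+w(L)$, and $W(e)\le2w(L)$ if $e$ meets $L$.
\end{itemize}
With $b$ denoting its coefficient, the valuation contributes $b\cdot O(w(J)+(1+\rho^2)^mw(L))=O(1/(\rho q^2))$. The whole rung contributes $O(1/\rho)$.
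\end{proof}

\noindent{\bf The construction.} Pad each class to $q^4$ elements with unused elements of price zero, and arrange it in a $q^2\times q^2$ grid. The game has three parts.

\smallskip{\sf (i) The inner part.} Every element $x$ has a block $V_x$ of weight $1$, which inherits the price of $x$. We identify a row or column of a grid with the union of its blocks, which has weight $q^2$. Every class $i$ has a ladder, which rises from weight $q^2/\zeta$ to weight $q^2\zeta$, and whose blocks have price $\gamma$ each. There is a drop from each row of class $i$ to the bottom of ladder $i$. There is also a drop from the top of ladder $i$ to each column of class $i+1$, with indices modulo $h$. Let $I$ be the set of all these boxes. We call these valuations \emph{inner}.

Every inner rung \emph{serves} all tuples. The drop of a row or column serves the tuples that have an element in it. The links serving a tuple $E=(x_1,\dots,x_h)$ thus form a cycle,
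\begin{equation}\label{eq:cycle}
V_{x_1}\to\text{ladder }1\to V_{x_2}\to\text{ladder }2\to\cdots\to V_{x_h}\to\text{ladder }h\to V_{x_1}.
\end{equation}
The cycle enters class $i$ through a column and leaves through a row, and these meet only in $V_{x_i}$.

\smallskip{\sf (ii) The flags.} A new set $F$ of weight $\zeta^{-6m}$ is split into equal parts $F_E$, one for each $E\in\cE$. We modify each inner valuation in two ways. It gives mass $\sigma/|F|$ to every box of $F_E$, for each tuple $E$ that it serves, and its coefficient is divided by $\sigma$.

\smallskip{\sf (iii) The outer part.} A new ladder $Y_0,\dots,Y_\ell$ rises from weight $w(F)/\zeta$ to weight $q^2\zeta^2$, and there is a drop from $F$ to $Y_0$. Finally, the \emph{price valuation} has head $Y_\ell$, tail $I$ and coefficient $1/(\rho\,w(Y_\ell))$. Over each inner block of price $\pi$, it spreads mass $\rho\pi$ uniformly.

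\smallskip
Let $M_E$ be the measure defined by the unmodified inner valuations that serve $E$. Then
\begin{equation}\label{eq:flag}
M(\{j\}\cup e')=M_E(e')/|F|\qquad\text{for all }j\in F_E\text{ and }e'\subseteq I\text{ with }|e'|=m-1.
\end{equation}
In words, a mine in $F_E$ switches on the cycle of $E$. The outer part pushes a strategy to open the flags early, and charges for the inner blocks that it opens before them.

Each ladder has $O(1)$ blocks, so $K=O(hq^2)=s^{1/2+o(1)}$. The price valuation has tail mass $O(\rho h\gamma)\le\Lambda$. We also have $w(I)\le3hq^2\zeta\le w(Y_\ell)/\Lambda^m$, and the total weight is at most $2w(Y_\ell)$. We can therefore choose $U=\rho^{O(1)}$, independently of $D$. Let $D=|\cE|\,\zeta^{6m+2}\beta^{mK+1}$. Then all blocks, cells and parts have an integral number of boxes, and the size conditions of Claim~\ref{cl:violate} hold in all its uses below.

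\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then $\val\le5$.
\end{lemma}
\begin{proof}
Let $H$ be the union of the blocks $V_x$ over a set of price $2$ that meets all tuples. The strategy begins by opening $H$. If it finds a mine there, it switches to the outer ladder, then opens the rest of $I$, and then $F$. Otherwise, it plays the strategy of Claim~\ref{cl:respect} on the path
$$
F,\ Y_0,\ \dots,\ Y_\ell,\ I\setminus H .
$$
When the first mine lies in $F$, that strategy opens everything outside $F\cup Y_0$ in an arbitrary order, which we now specify. Let the mine lie in $F_E$, where $E=(x_1,\dots,x_h)$, and let $V_{x_i}\subseteq H$. We open $Y_1,\dots,Y_\ell$, and then play the $(m-1)$-mine strategy of Claim~\ref{cl:respect} on $I\setminus H$, with the path obtained by cutting the cycle~\eqref{eq:cycle} at $V_{x_i}$. This path starts with the row of $x_i$ and ends with its column. In between, it has the blocks of the ladders and, for each $x_{i'}\ne x_i$, one set consisting of the row and the column of $x_{i'}$. The boxes of $H$ are omitted from all these sets, which makes the first and the last set disjoint. Both paths satisfy~\eqref{eq:path}, since $\zeta=\rho\Lambda^m$.

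\smallskip\emph{Outer valuations.} Mine sets that avoid $H$ contribute $O(1/\rho)$ by Claim~\ref{cl:respect}. A mine set that meets $H$ concerns only the price valuation. If it has two or more mines in $I$, then $W(e)\le w(I)+w(F)\le2w(Y_\ell)/\Lambda^m$, and such sets contribute $O(1/\rho)$. The remaining sets have one mine in $H$, which has mass $2\rho$, and all others in $Y_\ell$. They contribute at most $2\rho\cdot2w(Y_\ell)/(\rho\,w(Y_\ell))=4$.

\smallskip\emph{Inner valuations.} There are $O(hq^2)$ of them, and each has coefficient at most $\zeta/\sigma$. Under any strategy, the mine sets that avoid $F$ contribute at most
$$
O(hq^2)\cdot(\zeta/\sigma)\cdot(1+\Lambda)^m\cdot2q^2\zeta^2=O(\zeta^5/\sigma)=o(1).
$$
The total measure that the inner valuations give to $m$-sets is $O(hq^2\zeta\sigma^{m-1})=O(\zeta^{6m-4})$. The weight of $F\cup Y_0$, which is at most $2\zeta^{-6m}$, thus accounts for $o(1)$ of their cost, and we ignore it. If a mine set meets both $H$ and $F$, or has two mines in $F$, then nothing else is closed when its last mine is found. The remaining sets have exactly one mine in $F$ and none in $H$. By~\eqref{eq:flag} and Claim~\ref{cl:respect}, each box of $F$ accounts for $O(h/\rho)/|F|$, for a total of $o(1)$.
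\end{proof}

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable, then $\val\ge\gamma/(4(2m)^m)$.
\end{lemma}
\begin{proof}
Fix a strategy. Let $\theta$ be the first moment of its blank run at which at most a $\delta/2$ fraction of $F$ is closed.

Suppose that some block of the outer ladder becomes half open before $\theta$, and take the first block to do so. If it is $Y_0$, then by Claim~\ref{cl:violate}(a), the drop from $F$ contributes at least $(\Lambda/(2\rho))(\delta/(2m))^m$. Otherwise, the rung entering this block contributes $\Omega(\rho)$, by Claim~\ref{cl:violate}(b). Both quantities exceed $\gamma$.

We may therefore assume that half of $Y_\ell$ is closed at $\theta$. Call an inner block \emph{bought} if at least a quarter of it is open at $\theta$. If the bought blocks have total price at least $\gamma$, then the lemma follows from Claim~\ref{cl:violate}(a), applied to the price valuation with $f=1/2$ and $\mu\ge\rho\gamma/4$.

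In the remaining case, no ladder block is bought, and the bought elements miss at least a $\delta$ fraction of the tuples. So at least $\delta|F|/2$ boxes are opened by $\theta$ and lie in the part $F_E$ of a missed tuple $E$. Fix such a box $j$, and suppose that it holds the first mine. The continuation is a strategy for the $(m-1)$-mine game on the closed boxes, and we bound its cost under $M_E$. Initially, more than three quarters of every block on the cycle~\eqref{eq:cycle} is closed. In the blank run of the continuation, let $Q$ be the first of these blocks to become half open. Up to that moment, the continuation opens at least a quarter of $Q$, while at least half of the preceding block on the cycle stays closed. There are three cases.
\begin{itemize}
\item If $Q$ is entered by a rung, apply Claim~\ref{cl:violate}(b).
\item If $Q$ is the bottom of ladder $i$, apply Claim~\ref{cl:violate}(a) to the drop from the row of $x_i$, with $f=1/(2q^2)$ and $\mu\ge\Lambda/4$.
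\item If $Q=V_{x_i}$, apply Claim~\ref{cl:violate}(a) to the drop into the column of $x_i$, with $f=1/2$ and $\mu\ge\Lambda/(4q^2)$.
\end{itemize}
Since $\Lambda=\rho^2q^{2m}$, the continuation has cost $\Omega(\rho)$ in every case. Different boxes $j$ give different mine sets. By~\eqref{eq:flag}, the strategy has cost $\Omega(\delta\rho)$, which exceeds $\gamma$.
\end{proof}

\noindent{\bf Deciding the formula.} The scheduling instance has $n\le DU=2^{s^{1/2+o(1)}}$ jobs, and can be written down in time $n^{O(1)}$. Suppose that an algorithm as in the theorem exists. Run it on each of the at most $Kn^m$ pure realizations of positive probability, and compute their exact contribution to $\E[\sum_jS_j]$. If the formula is satisfiable, then Lemmas~\ref{lem:transfer} and~\ref{lem:yes} bound this contribution by $7D(\log\log n)^c\le7D(\log s)^c$. If it is not, then by Lemmas~\ref{lem:transfer} and~\ref{lem:no}, the contribution is $\Omega(D(\log s)^{2c})$. We can thus decide the formula in time $2^{O((\log n)^{2-\eta})}\le2^{s^{1-\eta/2+o(1)}}$, contradicting ETH.
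\end{proof}

\section{A Concluding Remark}

{\bf The dependence on the number of machines.} For fixed $m\ge4$, and under ETH, the best polynomial-time ratio lies between $(\log\log n)^{c}$ and $(\log n)^{1/m+o(1)}$. We do not close this gap. The constant hidden in Theorem~\ref{thm:alg} is $m^{O(m)}$, so the algorithm is useful only for few machines. The reduction uses one mine to select a tuple, two to identify a valuation of a rung, and one more to end the game. It therefore leaves open whether a constant ratio is possible on two or three machines.

\appendix
\section{Additional Details}

This appendix gives the lower bound for list policies and the two deferred proofs.

\subsection{List policies are insufficient}\label{app:list}

\begin{theorem}
For every fixed $m\ge2$, there are unit-weight instances on which every list policy has cost $\Omega(\log n/\log\log n)\cdot\opt$.
\end{theorem}
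\begin{proof}
Consider a ranking game with $K$ disjoint blocks of weight $1$, where $K$ is even. Each block has one valuation, with coefficient $1$ and with mass $1$ spread uniformly over the block. A strategy that leaves the block of the first mine to the end has cost at most $K$.

Now consider a fixed order, and the first $K/2$ blocks to become half open. At each of these moments, a weight of at least $K/4$ is closed. The mine sets inside the first half of a block have measure $\Omega(1)$, so the order has cost $\Omega(K^2)$.

Apply Lemma~\ref{lem:transfer}, whose proof holds for all $m\ge2$, with $U=K$ and $D=\beta^{mK+1}$. That proof turns a list policy into a fixed order. Hence every list policy has cost $\Omega(DK^2)$, while $\opt=O(DK)$ and $n=2^{O(K\log K)}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:long}}\label{app:long}

Number the jobs by the $t$-order, and write $p_j=p_j(t)$. Let $y_j$ be the probability that at least $m$ of the jobs $1,\dots,j-1$ are $t$-long. We first show that
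\begin{equation}\label{eq:probe}
\sum_jw_j\Pr[S_j^*>t]\ge\sum_jw_jy_j .
\end{equation}
Once a policy has started $m$ jobs that are $t$-long, it starts no other job by time $t$. So consider a process that inspects jobs one at a time, learns their sizes, collects their weights, and stops after a prescribed number of $t$-long jobs. With that number set to $m$, it can simulate any policy up to time $t$. It suffices to show that the $t$-order maximizes the expected weight collected by such a process.

By induction on the number of jobs, some optimal process follows the $t$-order after its first step, and so it follows a fixed list. Swapping adjacent jobs $i,j$ in a list matters only if exactly one more long job stops the process. In that case, the two orders collect $w_i+(1-p_i)w_j$ and $w_j+(1-p_j)w_i$ in expectation. The first is at least the second when $p_i/w_i\le p_j/w_j$. This proves~\eqref{eq:probe}.

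Let $\mu_j=p_1+\dots+p_j$, so that $\int_0^\infty\nu_t(x)^mdx=\sum_jw_j\min\{1,\mu_j\}^m$. Suppose first that $p_i\le\mu_j/(2m)$ for all $i\le j$, and that $\mu_j>0$. The jobs before $j$ can be split greedily into $m$ groups, each of total probability at least $\mu_j/(2m)$. Hence
$$
y_j\ge\big(1-e^{-\mu_j/(2m)}\big)^m\ge\big(\min\{1,\mu_j\}/(4m)\big)^m .
$$
Assign every other job $j$ with $\mu_j>0$ to some $i\le j$ with $p_i>\mu_j/(2m)$. The jobs $i,\dots,j$ have total weight at most $\mu_jw_i/p_i<2mw_i$. Thus the jobs assigned to $i$ have total weight less than $2mw_i$, and each of them satisfies $\min\{1,\mu_j\}^m\le2mp_i$. Altogether,
$$
\int_0^\infty\nu_t(x)^mdx\le(4m)^m\sum_jw_jy_j+4m^2\sum_iw_ip_i\le(4m)^mg(t).
$$

\subsection{Proof of Claim~\ref{cl:hitting}}\label{app:hitting}

A label cover instance consists of a bipartite graph with sides $A$ and $B$, alphabets $\Sigma_A$ and $\Sigma_B$, and a map $\pi_{uv}:\Sigma_A\to\Sigma_B$ for each edge $uv$. A labeling satisfies $uv$ if $\pi_{uv}$ maps the label of $u$ to the label of $v$. Moshkovitz and Raz~\cite{MR10} proved the following. For every $\varepsilon=\varepsilon(s)>0$, a 3SAT formula of size $s$ reduces to a label cover instance whose graph has size $s^{1+o(1)}\mathrm{poly}(1/\varepsilon)$, with $\log|\Sigma_A|\le\mathrm{poly}(1/\varepsilon)$ and $|\Sigma_B|\le\mathrm{poly}(1/\varepsilon)$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise, no labeling satisfies more than an $\varepsilon$ fraction of them.

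We take $\varepsilon=1/(17\gamma^2)$. For a small enough constant $c$, both $|\Sigma_A|$ and $2^{|\Sigma_B|}$ are $s^{o(1)}$, and the reduction takes polynomial time. We regard the two alphabets as disjoint, and create one class for each label. The class of $a\in\Sigma_A$ contains the pairs $(u,a)$ with $u\in A$, and the class of $b\in\Sigma_B$ contains the pairs $(v,b)$ with $v\in B$. The price of a pair is the fraction of edges incident to its vertex. Each class also has one dummy element of price $\gamma$. For each edge $uv$ and each $Z\subseteq\Sigma_B$, we create the tuple
$$
\{(u,a):\pi_{uv}(a)\in Z\}\ \cup\ \{(v,b):b\notin Z\},
$$
completed by the dummies of the remaining classes.

A labeling that satisfies all edges gives a set of price $2$. This set meets the tuple of $uv$ and $Z$ at $u$ if the label of $v$ lies in $Z$, and at $v$ otherwise.

Now let the formula be unsatisfiable, and take a set of price less than $\gamma$. It contains no dummy, and it assigns a list of labels to each vertex. The two lists of a random edge have expected total length less than $\gamma$. For at least three quarters of the edges, the total length is therefore at most $4\gamma$. Call an edge \emph{consistent} if its lists contain a satisfying pair of labels. If half of the edges were consistent, then choosing a random label from each non-empty list would satisfy an expected fraction of at least $\frac14(2\gamma)^{-2}>\varepsilon$ of the edges. So at least half of the edges are inconsistent. For each such edge $uv$, the set misses the tuple in which $Z$ is the list of $v$. The claim follows with $\delta=2^{-|\Sigma_B|-1}$.

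\end{document}
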